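\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[hmargin={1.25in,1.25in},vmargin={1.5in,1.5in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
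\newcommand{\Gal}{\mathrm{Gal}}

\title{Motives of holomorphic Yoshida lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the motive cut out of a Siegel threefold by a holomorphic Yoshida lift is isomorphic, in the category of Andr\'e, to the motive of the elliptic newform of higher weight. The level, the character and the cohomological weights are arbitrary. In particular, the Tate classes which endoscopy attaches to these lifts come from absolute Hodge classes.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper determines the Hodge structure, and more precisely the motive, attached to a holomorphic Yoshida lift. The answer is the one predicted by the Tate conjecture.

We start with the simplest case. Let $f_{1}$ and $f_{2}$ be elliptic newforms of weights $4$ and $2$ with the same character, which both transfer to a definite quaternion algebra. A theta lifting introduced by H. Yoshida (cf. \cite{Yo}, \cite{BS}) attaches to them a holomorphic $3$-form on a Siegel threefold. This form belongs to a piece of rank two in the third cohomology group, and the Galois representation on this piece is that of $f_{1}$ (cf. \cite{We09}). Hence there should be an algebraic correspondence between the Kuga--Sato threefold of $f_{1}$ and the Siegel threefold, and the two holomorphic $3$-forms should have the same periods.

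In general, let $\Pi_{1}$ and $\Pi_{2}$ be cuspidal representations of $GL_{2}(\A)$ with the same central character, generated by newforms of weights $k_{1}>k_{2}\geq 2$. They define an endoscopic packet of $GSp_{4}$. The finite parts $\pi_{f}$ of its members are indexed by the sets $\Sigma$ of primes at which both $\Pi_{1}$ and $\Pi_{2}$ are discrete series. Each $\pi_{f}$ cuts out a motive $M(\pi_{f})$ of rank two. If $\#\Sigma$ is even, its Galois representation is a Tate twist of that of $\Pi_{2}$. If $\#\Sigma$ is odd, then $\pi_{f}$ is generated by holomorphic Yoshida lifts and the Galois representation is that of $\Pi_{1}$.

The even case was studied by N. Sweeting (cf. \cite{Sw}), over totally real fields and for suitable pairs of weights. She showed that a natural algebraic cycle gives the expected Tate class exactly when $\pi_{f}$ is generic, and she constructed Hodge classes for the non generic members. Earlier, A. Ichino and K. Prasanna had constructed Hodge classes for the Jacquet--Langlands correspondence (cf. \cite{IP}).

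We consider the odd case. The class of a holomorphic form is not supported on any divisor, so it cannot be reached by pushing forward from Humbert surfaces. The Petersson norms of holomorphic Yoshida lifts have been compared with those of elliptic newforms (cf. \cite{BDS}, \cite{Sa}), but a Petersson norm does not determine a Hodge structure. We write $M(\Pi_{1})$ for the motive of $\Pi_{1}$. The Tate conjecture implies the following statement.

\begin{conj}\label{conjecture}
If $\#\Sigma$ is odd, there is an isomorphism between the rational Hodge structures of $M(\Pi_{1})$ and $M(\pi_{f})$ which respects the de Rham structures and the Galois actions.
\end{conj}

We prove a stronger result (cf. Theorem \ref{main} and Corollary \ref{tate}).

\begin{thm}
If $\#\Sigma$ is odd, then $M(\Pi_{1})$ and $M(\pi_{f})$ are isomorphic in the category of motives defined by motivated cycles. In particular, Conjecture \ref{conjecture} is true.
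\end{thm}

No hypothesis is made on the levels, on the character, or on the non vanishing of $L$-values, and the forms may have complex multiplication. Motivated cycles are absolute Hodge classes, and they are algebraic if the standard conjecture of Lefschetz type holds (cf. \cite{Andre}). We do not prove that our cycles are algebraic.

The theorem gives all the periods of a Yoshida lift (cf. Corollary \ref{periods}).

\begin{thm}
The periods of a non zero holomorphic Yoshida lift with algebraic Fourier coefficients span the same $\Qb$-vector space as the periods of the newform of higher weight.
\end{thm}

Let us explain the proof. We do not compare the two varieties directly. We lift $\Pi_{1}$ to a \emph{non cuspidal} representation of a larger group, a quaternionic unitary group of real type $SO^{*}(8)$. Its Shimura variety has dimension $6$. It contains Siegel threefolds, and it has modular curves at its boundary.

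The first step is to construct holomorphic differential forms on a Kuga variety over this sixfold. They are theta series which depend on $\Pi_{1}$ but not on $\Pi_{2}$. Their restrictions to the boundary are given by elliptic modular forms in $\Pi_{1}$. Their restrictions to the Siegel threefolds span all the Yoshida lifts. This is done in section $2$.

The second step is a vanishing theorem, proved in section $3.2$: a holomorphic form of this degree is determined by its restrictions to the boundary. Since motives are semisimple, we can then invert the first restriction and compose with the second.

Several ideas come from earlier work. The use of a quaternionic unitary group as an ambient group for Hodge classes is due to Ichino and Prasanna \cite{IP}. Differential forms given by theta series go back to Freitag and Anderson (cf. \cite{Fr}, \cite{Anderson}). The vanishing theorem is of the same kind as the results of Weissauer \cite{We83} for Siegel varieties and of Ma \cite{Ma} for orthogonal modular varieties. The fact that residual classes of lowest degree survive at the boundary is due to Rohlfs and Speh \cite{RS}. We give direct proofs of the two statements of this kind that we need.

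\section{Preliminaries}

\subsection{Basic notation}

We regard $\Qb$ as a subfield of $\C$ and write $e(z)=e^{2\pi iz}$. We fix $\Pi_{1}$, $\Pi_{2}$ and $\Sigma$ as in the introduction, with $\#\Sigma$ odd. The weights have the same parity, so $k_{1}\geq 4$. We put
$$w=k_{1}-1,\qquad m=k_{1}-2,\qquad a=k_{1}-4.$$
Let $D$ be the quaternion algebra over $\Q$ ramified at $\Sigma\cup\{\infty\}$. We denote by $\cO$ a maximal order, by $D^{1}$ the group of elements of reduced norm one, and by $\Pi_{i}^{D}$ the Jacquet--Langlands transfer of $\Pi_{i}$.

Let $U$ be a smooth quasi-projective complex variety and $\overline{U}$ a smooth projective compactification. We write $\Omega(U)$ for the space of holomorphic $w$-forms on $U$ which extend to $\overline{U}$. It does not depend on $\overline{U}$, its elements are closed, and it equals $H^{w,0}(\overline{U})$. A morphism $U\rightarrow U'$ gives a pullback $\Omega(U')\rightarrow\Omega(U)$, and a finite \'etale morphism also gives a trace. Both maps are induced by the closure of the graph.

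\subsection{Motives}

By a \textbf{motive} we mean an object of Andr\'e's category of pure motives, whose morphisms are the motivated correspondences. The base field is $\Qb$ unless we say otherwise. We write $h^{w}(\overline{U})$ for the motive with Betti realization $H^{w}(\overline{U},\Q)$. We use the following facts (cf. Th\'eor\`eme $0.4$ and section $2.5$ of \cite{Andre}).
\begin{enumerate}
\item The category is abelian and semisimple, and algebraic correspondences give morphisms. The Betti realization is faithful and exact.
\item Morphisms are absolute Hodge classes. In particular they respect the Hodge decompositions and the de Rham structures.
\item Extension of the base field from $\Qb$ to $\C$ does not change the morphisms. For two motives defined over $\Q$, the group $\Gal(\Qb/\Q)$ acts on the morphisms through a finite quotient, compatibly with the realizations. The invariants are the morphisms over $\Q$.
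\end{enumerate}

We also use motives with coefficients in a number field $E\subset\C$. We write $M_{\C}$ for the extension of coefficients along this embedding, so that $\Hom(M_{\C},M'_{\C})=\Hom(M,M')\otimes_{E}\C$.

\subsection{The two motives}

For $n=1,2$, let $Sh_{n}$ be the Siegel modular variety over $\Q$ of degree $n$ and of sufficiently small principal level. Let $\cA_{n}^{r}$ be the $r$-th fibre power of its universal abelian scheme. A connected component of $\cA_{n}^{r}(\C)$ is a quotient of $\fh_{n}\times(\C^{n})^{r}$, where $\fh_{n}$ is the Siegel upper half space. We denote the coordinates by $(z,v_{1},\dots,v_{r})$.

Let $V_{1}$ be the local system $\Sym^{m}$ on $Sh_{1}$, and let $V_{2}$ be the local system on $Sh_{2}$ of highest weight $(\frac{k_{1}+k_{2}}{2}-3,\frac{k_{1}-k_{2}}{2}-1)$. The interior cohomology groups $H^{1}_{!}(Sh_{1},V_{1})$ and $H^{3}_{!}(Sh_{2},V_{2})$ are cut out of $H^{w}_{!}(\cA_{1}^{m})$ and $H^{w}_{!}(\cA_{2}^{a})$ by relative algebraic correspondences (cf. \cite{Sc}, \cite{Ancona}).

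The interior cohomology of a smooth variety is a subquotient of the cohomology of a normal crossing compactification, defined by the restriction and Gysin maps of the boundary divisors. Hence these groups are the realizations of motives over $\Q$, on which the Hecke algebras act. As usual we twist $\Pi_{1,f}$ and $\pi_{f}$ by the power of the absolute value required by $V_{1}$ and $V_{2}$. Let $E\subset\C$ be a number field over which the two Hecke modules are defined. Their multiplicity spaces are motives $M(\Pi_{1})$ and $M(\pi_{f})$ over $\Q$ with coefficients in $E$. They do not depend on the level.

The motive $M(\Pi_{1})$ has rank two and Hodge types $(w,0)$, $(0,w)$. A holomorphic form $f$ in $\Pi_{1}$ gives an element
$$\omega_{f}=f(z)\,dz\wedge dv_{1}\wedge\cdots\wedge dv_{m}\in\Omega(\cA_{1}^{m}).$$

Let $\St$ be the standard representation of $GL_{2}$. The $(w,0)$-part of $H^{3}_{!}(Sh_{2},V_{2})$ is the space of Siegel cusp forms of weight $\Sym^{k_{2}-2}\otimes\det^{(k_{1}-k_{2})/2+2}$ (cf. chapter VI of \cite{FC}). This weight is a direct summand of $\det^{3}\otimes\St^{\otimes a}$, and such a cusp form $F$ corresponds to
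$$\omega_{F}=dz_{11}\wedge dz_{12}\wedge dz_{22}\wedge\sum_{p_{1},\dots,p_{a}\in\{1,2\}}F_{p_{1}\cdots p_{a}}(z)\,dv_{1,p_{1}}\wedge\cdots\wedge dv_{a,p_{a}}\in\Omega(\cA_{2}^{a}).$$

\begin{thm}[Roberts \cite{Ro}, Weissauer \cite{We09}]\label{endoscopy}
The motive $M(\pi_{f})$ has rank two and Hodge types $(w,0)$, $(0,w)$. The Siegel cusp forms of the above weight which are $\pi_{f}$-isotypic belong to the theta lift of $\Pi_{2}^{D}\boxtimes\Pi_{1}^{D}$ from $GSO(D)$.
\end{thm}

We call these cusp forms the \textbf{Yoshida lifts}.

\subsection{Quaternionic theta series}

We fix an isomorphism $D_{\C}=D\otimes\C\cong M_{2}(\C)$. A column vector $x\in D_{\C}^{n}$ is then a $2n\times 2$ matrix, and we denote its first column by $\xi(x)\in\C^{2n}$. On $\C^{2n}=(\C^{2})^{n}$ we have the alternating form
$$J(\xi,\xi')=\sum_{p=1}^{n}\det(\xi_{p},\xi'_{p}).$$
For a matrix $g$ over $D_{\C}$, let $g^{*}$ be its conjugate transpose, where the main involution of $D$ is extended $\C$-linearly. For square matrices this is the adjoint with respect to $J$.

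Let $\Her_{n}$ be the space of $n\times n$ matrices with $Z^{*}=Z$. For $Z\in\Her_{n}(D_{\C})$ the form $Z(\xi,\xi'):=J(\xi,Z\xi')$ is alternating. If $x$ has columns $\xi$ and $\xi'$, then $Z[x]:=x^{*}Zx$ is the scalar $Z(\xi,\xi')$. We put
$$\cH_{n}=\{Z_{1}+iZ_{2}\mid Z_{1},Z_{2}\in\Her_{n}(D\otimes\R),\ Z_{2}>0\}.$$
The matrices with scalar entries form the subspace $\fh_{n}$, and $\cH_{1}=\fh_{1}$.

Let $\mathcal{B}$ be the space of restrictions to $D^{1}(\A)$ of the automorphic forms in $\Pi_{1}^{D}$. It does not change if $\Pi_{1}^{D}$ is replaced by a twist, for example by its dual. Let $\varphi\in\mathcal{B}$, let $\Phi$ be a Schwartz function on $D^{n}\otimes\A_{f}$, and let $P$ be a homogeneous polynomial of degree $m$ on $\C^{2n}$, possibly vector valued. For $Z\in\cH_{n}$ we define
\begin{equation}\label{theta}
\theta_{n}(\Phi,\varphi,P)(Z)=\int\limits_{D^{1}(\Q)\backslash D^{1}(\A)}\varphi(h)\sum_{x\in D^{n}}\Phi(xh_{f})\,P(\xi(xh_{\infty}))\,e(Z[x])\,dh.
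\end{equation}

For $n=1$ this is the lifting of Eichler and Shimizu, which realizes the Jacquet--Langlands correspondence.

\begin{prop}[cf. \cite{Sh}]\label{shimizu}
If $P$ is scalar valued, then $\theta_{1}(\Phi,\varphi,P)$ is a cusp form of weight $k_{1}$. It is the restriction to a connected component of a holomorphic form in $\Pi_{1}$.
\end{prop}

For $n=2$ we recover the Yoshida lifts. Given $t=(t_{1},\dots,t_{a})\in(\C^{2})^{a}$, we define a polynomial in $\xi=(\xi_{1},\xi_{2})$ with values in differential forms by
\begin{equation}\label{Pt}
P_{t}(\xi)=\det(\xi_{1},\xi_{2})\,dz_{11}\wedge dz_{12}\wedge dz_{22}\wedge\bigwedge_{i=1}^{a}\Big(\sum_{p=1}^{2}\det(\xi_{p},t_{i})\,dv_{i,p}\Big).
\end{equation}

\begin{lem}\label{yoshida}
Let $F$ be a Yoshida lift. On each connected component, $\omega_{F}$ is a finite linear combination of forms $\theta_{2}(\Phi,\varphi,P_{t})(z)$, $z\in\fh_{2}$.
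\end{lem}

\begin{proof}
By Theorem \ref{endoscopy}, on a given component $F$ is a finite sum of integrals
$$\int\limits_{SO(D)(\Q)\backslash SO(D)(\A)}\psi(h)\sum_{x\in D^{2}}\Phi(h_{f}^{-1}x)\,Q(h_{\infty}^{-1}x)\,e(z[x])\,dh.$$
Here $\psi$ is the restriction of a form in $\Pi_{2}^{D}\boxtimes\Pi_{1}^{D}$, and $Q$ is a pluriharmonic $GL_{2}$-equivariant polynomial on $D^{2}_{\C}$ with values in $\det\otimes\St^{\otimes a}$. In particular $Q$ has degree $a+2=m$.

The right multiplications form a normal subgroup $D^{1}$ of $SO(D)$, and we may assume that this is the factor which carries $\Pi_{1}^{D}$. We replace $h$ by $h_{0}h$ and integrate first over $h_{0}\in D^{1}(\Q)\backslash D^{1}(\A)$. As $h$ runs through a compact set, the inner integrals are modular forms of a fixed weight and level. So they span a finite dimensional space, and $F$ is a finite linear combination of them. Each of them has the shape (\ref{theta}) with $\varphi\in\mathcal{B}$, except that $P(\xi(x))$ is replaced by an equivariant polynomial $Q'(x)$ of degree $m$.

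The function $\varphi$ has type $\Sym^{m}$ under $D^{1}(\R)$. Hence only the $\Sym^{m}$-isotypic part of $Q'$ contributes. By the Cauchy formula, this isotypic part of the polynomials of degree $m$ on $\C^{4}\otimes\C^{2}$ is the tensor product of $\Sym^{m}$ with the polynomials of degree $m$ on $\C^{4}$. We may therefore assume that $Q'(x)=P(\xi(xk))$, where $k\in D^{1}(\R)$ and $P$ is $GL_{2}$-equivariant. We remove $k$ by translating $\varphi$.

Finally, the orbit under $GL_{2}$ of a point with $\det(\xi_{1},\xi_{2})\neq 0$ is dense in $\C^{4}$. So $P$ is determined by its value at this point. The polynomials $P_{t}$ are equivariant, and their values at this point span $\det\otimes\St^{\otimes a}$. Thus $P$ is a linear combination of them.
\end{proof}

\section{Holomorphic forms on a quaternionic Kuga variety}

\subsection{Construction of the variety}

Let $G$ be the group over $\Q$ with
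$$G(\Q)=\left\{g\in GL_{4}(D)\ \Big|\ g^{*}\begin{pmatrix}0&1_{2}\\-1_{2}&0\end{pmatrix}g=\begin{pmatrix}0&1_{2}\\-1_{2}&0\end{pmatrix}\right\}.$$
It contains $Sp_{4}$, and $G(\R)\cong SO^{*}(8)$. We write $g=(g_{pq})$ in blocks of size $2$ and put $j=j(g,Z)=g_{21}Z+g_{22}\in GL_{4}(\C)$. The group $G(\R)$ acts on $\cH_{2}\times(D_{\C}^{2})^{a}$ by
$$g\cdot(Z,u)=\big((g_{11}Z+g_{12})j^{-1},\ (j^{*})^{-1}u\big),\qquad u=(u_{1},\dots,u_{a})$$
(cf. \cite{Kr}). The pullback of $dZ$ by $g$ is $(j^{*})^{-1}\,dZ\,j^{-1}$. We denote the pullback of a differential form $\omega$ by $\omega|g$.

Let $\Gamma\subset G(\Q)\cap GL_{4}(\cO)$ be a neat congruence subgroup and let $X=\Gamma\backslash\cH_{2}$. This is a connected Shimura variety of dimension $6$. Let $Y$ be the quotient of $\cH_{2}\times(D_{\C}^{2})^{a}$ by $\Gamma$ and by the translations
\begin{equation}\label{translations}
u\mapsto u+Z\ell+\ell',\qquad \ell,\ell'\in(\cO^{2})^{a}.
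\end{equation}
It is the $a$-th fibre power of an abelian scheme over $X$. If $k_{1}=4$ then $Y=X$.

\begin{df}
We denote by $\Omega_{3}(Y)$ the space of forms in $\Omega(Y)$ which can be written
\begin{equation}\label{shape}
\omega=\sum_{I}\alpha_{I}\wedge du_{I},
\end{equation}
where the $\alpha_{I}$ are holomorphic $3$-forms on $\cH_{2}$, and $du_{I}$ runs over the exterior products of $a$ of the differentials of the coordinates of $u$.
\end{df}

\begin{lem}\label{submotive}
There is a submotive $H$ of $h^{w}(\overline{Y})$ with $H^{w,0}=\Omega_{3}(Y)$. If $\omega\in\Omega_{3}(Y)$ and $g\in G(\Q)$, then $\omega|g$ also has the shape (\ref{shape}).
\end{lem}

\begin{proof}
Multiplication by $2$ on the fibres of $Y$ defines an endomorphism of $h^{w}(\overline{Y})$. Let $H$ be its generalized eigenspace for the eigenvalue $2^{a}$. The Taylor expansion in $u$ shows that $H^{w,0}$ consists of the forms which are homogeneous of degree $a$ in $(u,du)$. The coefficients of such a form are polynomials in $u$ and are periodic under a Zariski dense lattice. Hence they do not depend on $u$, which gives (\ref{shape}). The form $\omega|g$ is also homogeneous and periodic, so the same argument applies to it.
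\end{proof}

For $\omega\in\Omega_{3}(Y)$ and $g\in G(\Q)$ we therefore have a Fourier expansion
\begin{equation}\label{fourier}
\omega|g=\sum_{T\in\Her_{2}(D)}\omega_{g,T}\,e(\langle T,Z\rangle),
\end{equation}
where $\langle T,Z\rangle$ is half the trace of $TZ\in M_{4}(\C)$ and the forms $\omega_{g,T}$ have constant coefficients. By the Koecher principle only positive semidefinite $T$ occur.

\subsection{The boundary}\label{boundary section}

The variety $Y$ is a connected component of a mixed Shimura variety. We recall what we need about its smooth projective toroidal compactifications $\overline{Y}$ (cf. chapters $6$ to $9$ of \cite{Pi}, and \cite{AMRT} for $a=0$).

The boundary divisors correspond to rational rays in certain cones. Explicitly, a divisor is given by an element $g\in G(\Q)$ and a pair $(y,y\ell)$, where $y\in\Her_{2}(D)$ is non zero and positive semidefinite and $\ell\in(D^{2})^{a}$. Near a general point of the divisor there are coordinates $(q,b)$ such that the divisor is $q=0$, and such that the point $(q,b)$ with $q\neq 0$ is represented by
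\begin{equation}\label{chart}
g\cdot\Big(\frac{\log q}{2\pi i}\,(y,y\ell)+c(b)\Big),
\end{equation}
with $c$ holomorphic. Any given rational ray occurs after a refinement of the cone decomposition.

We now write
$$Z=\begin{pmatrix}\tau&\zeta\\ \zeta^{*}&\tau'\end{pmatrix},\qquad u_{i}=\begin{pmatrix}u_{i}'\\ u_{i}''\end{pmatrix},\qquad \zeta,u_{i}',u_{i}''\in D_{\C}.$$
For $g\in G(\Q)$ we consider the ray with $y=\mathrm{diag}(0,y_{0})$ and $\ell=0$. In this case $q=e(\tau'/y_{0})$ and $b=(\tau,\zeta,u',u'')$. Letting $q$ tend to $0$ defines a morphism of algebraic varieties $B_{g}\rightarrow\overline{Y}$, where $B_{g}$ is smooth and uniformized by $b$. The variety $B_{g}$ is a torus torsor, with fibre coordinates $u''$, over an abelian scheme on a modular curve. The fibre of this abelian scheme at $\tau$ has coordinates $(\zeta,u')$, and it is the quotient of $D_{\C}^{a+1}$ by a lattice commensurable with $(\Z+\Z\tau)\otimes\cO^{a+1}$. In particular, at a sufficiently small level, every $\Q$-linear form on $D^{a+1}$ has a non zero multiple which defines a morphism from $B_{g}$ to the universal elliptic curve.

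We denote the pullback by
$$r_{g}:\Omega_{3}(Y)\rightarrow\Omega(B_{g}).$$
In (\ref{fourier}), the terms which are not divisible by $q$ are those with $T=\mathrm{diag}(t,0)$. They do not involve $d\tau'$, because $\omega$ has no pole along $q=0$. Consequently
\begin{equation}\label{constant term}
r_{g}(\omega)=\sum_{t\geq 0}\omega_{g,\mathrm{diag}(t,0)}\,e(t\tau),
\end{equation}
and $r_{g}(\omega)=0$ if and only if all these coefficients vanish.

\subsection{Differential forms given by theta series}

Let $\xi\in\C^{4}$ be non zero. The product $dZ(\xi,\nu_{1})\wedge dZ(\xi,\nu_{2})\wedge dZ(\xi,\nu_{3})$ is alternating in $\nu_{1},\nu_{2},\nu_{3}\in\C^{4}/\C\xi$. Hence there is a unique $3$-form $\eta(\xi)$ on $\cH_{2}$ such that
\begin{equation}\label{eta}
dZ(\xi,\nu_{1})\wedge dZ(\xi,\nu_{2})\wedge dZ(\xi,\nu_{3})=\det(\xi,\nu_{1},\nu_{2},\nu_{3})\,\eta(\xi).
\end{equation}
The map $\eta$ is regular on $\C^{4}\setminus\{0\}$ and homogeneous of degree $2$, so it is a quadratic polynomial. By construction,
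\begin{equation}\label{kill}
\eta(\xi)\wedge dZ(\xi,\nu)=0\qquad\text{for all }\nu\in\C^{4}.
\end{equation}

We define a polynomial of degree $m$ with values in $w$-forms, and its theta series, by
$$\mathbf{P}(\xi)=\eta(\xi)\wedge\bigwedge_{i=1}^{a}J\big(\xi,d\xi(u_{i})\big),\qquad \omega(\Phi,\varphi)=\theta_{2}(\Phi,\varphi,\mathbf{P}).$$
Here $d\xi(u_{i})$ is the differential of the first column of $u_{i}$.

\begin{prop}\label{theta forms}
For $g\in G(\Q)$ we have $\omega(\Phi,\varphi)|g=\omega(\Phi_{g},\varphi)$ for some Schwartz function $\Phi_{g}$. If $\Gamma$ is small enough, then $\omega(\Phi,\varphi)\in\Omega_{3}(Y)$.
\end{prop}

\begin{proof}
The Weil representation of the dual pair $(G,D^{1})$ gives a smooth action of $G(\A_{f})$ on the Schwartz functions, which commutes with the right translations by $D^{1}(\A_{f})$ (cf. \cite{Ku}). Let $\Phi_{g}$ be the image of $\Phi$ by $g^{-1}$. For $s\in\C^{2}$ and a polynomial $P$ of degree $m$ on $\C^{4}$, the theta transformation formula reads
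\begin{equation}\label{transformation}
\sum_{x\in D^{2}}\Phi(x)\,P(xs)\,e((gZ)[x])=\det(j)\sum_{x\in D^{2}}\Phi_{g}(x)\,P(jxs)\,e(Z[x]).
\end{equation}
Indeed, this is immediate on the Siegel parabolic subgroup, and it is the Poisson formula for $Z\mapsto -Z^{-1}$. These elements generate $G(\Q)$. No term of lower degree appears in the Fourier transform, because $Z[x]$ is bilinear in the two columns of $x$, so that $P(xs)$ is harmonic for every quadratic form $Z[x]$.

By (\ref{eta}) we have $\eta(\xi)|g=\det(j)^{-1}\eta(j^{-1}\xi)$. Since $dj^{*}=dZ\,g_{21}^{*}$, the pullback of $J(\xi,d\xi(u_{i}))$ is the sum of $J(j^{-1}\xi,d\xi(u_{i}))$ and a term $dZ(j^{-1}\xi,\nu)$. The last term is killed by (\ref{kill}). We obtain
$$\mathbf{P}(\xi)|g=\det(j)^{-1}\,\mathbf{P}(j^{-1}\xi).$$
Together with (\ref{transformation}) this proves the first assertion, and shows that $\omega(\Phi,\varphi)$ is invariant under a congruence subgroup. A translation (\ref{translations}) changes $J(\xi,d\xi(u_{i}))$ by $dZ(\xi,\xi(\ell_{i}))$, so it fixes $\mathbf{P}(\xi)$ by (\ref{kill}). Thus $\omega(\Phi,\varphi)$ is a holomorphic form on $Y$ of the shape (\ref{shape}).

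It remains to show that it has no pole along a boundary divisor. We use the chart (\ref{chart}). By the first assertion we may ignore $g$. The forms $dZ$ and $du$ have at most logarithmic poles, and the term of index $x$ contains the factor $q^{y[x]}$ with $y[x]\geq 0$. Hence
$$\omega(\Phi,\varphi)=\beta+\frac{dq}{q}\wedge\beta',$$
where $\beta$ and $\beta'$ do not involve $dq$ and have bounded holomorphic coefficients. The value of $\beta'$ at $q=0$ comes from the terms with $y[x]=0$.

For such a term we have $yx=0$, since $y$ is semidefinite. Every $\xi$ in the column space of $x$ then satisfies $J(\xi,y\nu)=J(y\xi,\nu)=0$ for all $\nu$. So neither $dZ(\xi,\nu)$ nor $J(\xi,d\xi(u_{i}))$ involves $dq/q$, and neither does $\mathbf{P}(\xi)$. Therefore $\beta'$ is divisible by $q$ and the form extends.
\end{proof}

\subsection{The two restrictions}

\begin{prop}\label{to boundary}
Let $g\in G(\Q)$. On a finite \'etale cover of $B_{g}$, the form $r_{g}(\omega(\Phi,\varphi))$ is a linear combination of pullbacks of forms $\omega_{f}$, $f\in\Pi_{1}$, by morphisms to $\cA_{1}^{m}$.
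\end{prop}

\begin{proof}
We apply (\ref{constant term}) to $\omega(\Phi_{g},\varphi)$. The term of index $x$ has $T=xx^{*}$, so only the vectors $x=(x_{1},0)$ remain. For these we have $\xi=(\xi_{1},0)$. Let $e_{1},e_{2}$ be the standard basis of $\C^{2}$. We take $\nu_{1}\in\C^{2}\oplus 0$, $\nu_{2}=(0,e_{1})$ and $\nu_{3}=(0,e_{2})$ in (\ref{eta}) and get
$$\mathbf{P}(\xi_{1},0)=d\tau\wedge\det(\xi_{1},d\zeta\,e_{1})\wedge\det(\xi_{1},d\zeta\,e_{2})\wedge\bigwedge_{i=1}^{a}\det(\xi_{1},du_{i}'\,e_{1}).$$
We expand this in the coordinates of $(\zeta,u')$ given by a $\Q$-basis of $D^{a+1}$. It follows that $r_{g}(\omega(\Phi,\varphi))$ is a finite sum of forms
$$\theta_{1}(\Phi',\varphi,P)(\tau)\,d\tau\wedge d\lambda_{1}\wedge\cdots\wedge d\lambda_{m}.$$
Here $\Phi'(x_{1})=\Phi_{g}(x_{1},0)$, the polynomial $P$ on $\C^{2}$ has degree $m$, and $\lambda_{1},\dots,\lambda_{m}$ are $\Q$-linear forms on $D^{a+1}$. At a sufficiently small level, multiples of the $\lambda_{i}$ define a morphism to $\cA_{1}^{m}$. We conclude by Proposition \ref{shimizu}.
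\end{proof}

\begin{prop}\label{to siegel}
Let $F$ be a Yoshida lift. On a finite \'etale cover of each connected component of $\cA_{2}^{a}$, the form $\omega_{F}$ is a linear combination of pullbacks of forms $\omega(\Phi,\varphi)$ by morphisms to $Y$.
\end{prop}

\begin{proof}
Let $d_{1},\dots,d_{a}\in\cO$. At a sufficiently small level, the map
$$(z,v_{1},\dots,v_{a})\mapsto(z,v_{1}d_{1},\dots,v_{a}d_{a})$$
defines a morphism from a connected component of $\cA_{2}^{a}$ to $Y$.

On $\fh_{2}$ we have $dZ(\xi,\nu)=\sum_{p,q}\det(\xi_{p},\nu_{q})\,dz_{pq}$ for $\nu=(\nu_{q})_{q}\in(\C^{2})^{2}$. Let $\delta=\det(\xi_{1},\xi_{2})$. We evaluate (\ref{eta}) on the three vectors $(\xi_{2},0)$, $(0,\xi_{2})$ and $(0,\xi_{1})$. The left hand side is $-\delta^{3}\,dz_{11}\wedge dz_{12}\wedge dz_{22}$ and the determinant is $-\delta^{2}$. Hence $\eta(\xi)$ restricts to $\delta\,dz_{11}\wedge dz_{12}\wedge dz_{22}$.

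It follows that the pullback of $\mathbf{P}$ is the polynomial $P_{t}$ of (\ref{Pt}) with $t_{i}=\xi(d_{i})$. The vectors $\xi(d)$, $d\in\cO$, span $\C^{2}$, and $P_{t}$ is multilinear in $t$. We conclude by Lemma \ref{yoshida}.
\end{proof}

\section{Comparison of the two motives}

\subsection{Basic lemmas}

We fix a generator $\omega_{1}$ of the $(w,0)$-line of $M(\Pi_{1})_{\C}$.

\begin{df}
A form $\omega\in\Omega(U)$ is \textbf{of type $\Pi_{1}$} if it is the image of $\omega_{1}$ by a morphism $M(\Pi_{1})_{\C}\rightarrow h^{w}(\overline{U})_{\C}$.
\end{df}

\begin{lem}\label{formal}
The forms of type $\Pi_{1}$ make up a vector space which is stable under pullbacks and traces. A form which becomes of type $\Pi_{1}$ on a finite \'etale cover is of type $\Pi_{1}$. The forms $\omega_{f}$ with $f\in\Pi_{1}$ are of type $\Pi_{1}$.
\end{lem}

\begin{proof}
Pullbacks and traces are induced by algebraic correspondences, and the trace of a pullback is a non zero multiple of the original form. For the last assertion, the $\Pi_{1,f}$-isotypic part of the motive $H^{1}_{!}(Sh_{1},V_{1})_{\C}$ is a sum of copies of $M(\Pi_{1})_{\C}$. By semisimplicity it lifts to a direct summand of $h^{w}(\overline{\cA_{1}^{m}})_{\C}$. This summand contains $\omega_{f}$, because restriction to an open subvariety is injective on classes of type $(w,0)$.
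\end{proof}

\begin{lem}\label{splitting}
Let $r:H\rightarrow H'$ be a morphism of motives of weight $w$ which is injective on $H^{w,0}$. There is a morphism $r':H'\rightarrow H$ such that $r'\circ r$ is the identity on $H^{w,0}$.
\end{lem}

\begin{proof}
By semisimplicity we can write $H=\ker(r)\oplus H_{1}$ and find $r'$ such that $r'\circ r$ is the projection on $H_{1}$. The motive $\ker(r)$ has no part of type $(w,0)$. Hence $H^{w,0}=H_{1}^{w,0}$.
\end{proof}

\subsection{A vanishing theorem}

\begin{thm}\label{vanishing}
Let $\omega\in\Omega_{3}(Y)$. If $r_{g}(\omega)=0$ for all $g\in G(\Q)$, then $\omega=0$.
\end{thm}

\begin{proof}
Every singular semidefinite $T\in\Her_{2}(D)$ is equivalent to a matrix $\mathrm{diag}(t,0)$ under the Levi subgroup $GL_{2}(D)$ of $G(\Q)$. By (\ref{constant term}), the hypothesis implies that $\omega_{g,T}=0$ for all $g$ unless $T$ is positive definite. In other words, the automorphic form $(\alpha_{I})_{I}$ is a cusp form.

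We first interpret $\omega$ as a harmonic form on $X$. Let $\mathcal{V}$ be the local system on $X$ given by the cohomology of degree $a$ of the fibres of $Y$. It comes from a representation of $G(\R)$, and we equip it with its Hodge metric. We introduce real coordinates $\ell,\ell'$ on the fibres by $u=Z\ell+\ell'$. In these coordinates $\omega$ is polynomial and periodic in $\ell$, hence independent of $\ell$. Thus
$$\omega=\sum_{I}\alpha_{I}\wedge(Z\,d\ell+d\ell')_{I}.$$
The products of the $d\ell$ and $d\ell'$ form a flat basis of $\mathcal{V}$. So $\omega$ is a closed $3$-form on $X$ with values in $\mathcal{V}$, of total Hodge type $(w,0)$. It is bounded since it is cuspidal, and hence square integrable.

We decompose the differential as $d=d'+d''$, of total types $(1,0)$ and $(0,1)$. We have $d''\omega=0$ because $\omega$ is closed. The adjoint of $d''$ kills $\omega$ because there is no form of type $(w,-1)$. By the K\"ahler identities for variations of Hodge structure (cf. \cite{Zu}), the Laplacian of $d$ is twice that of $d''$. Therefore $\omega$ is harmonic.

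We now use the fact that $3$ is half of the dimension of $X$. The Pfaffian is a non degenerate quadratic form on the $6$-dimensional space $\Her_{2}(D_{\C})$. The substitution $dZ\mapsto(j^{*})^{-1}dZ\,j^{-1}$ preserves it up to a scalar. Since $GL_{4}(\C)$ is connected, this substitution commutes with the associated star operator $\star$ on holomorphic $3$-forms. We decompose $\alpha_{I}=\alpha_{I}^{+}+\alpha_{I}^{-}$ along the two eigenspaces of $\star$. This gives a decomposition $\omega=\omega^{+}+\omega^{-}$ into square integrable forms on $X$ with values in $\mathcal{V}$.

By Kuga's lemma (cf. chapter II of \cite{BW}), the Laplacian is the difference of the Casimir operators of $\Gamma\backslash G(\R)$ and of the coefficients. Hence it commutes with the $G(\R)$-invariant operator $\star\otimes 1$, and $\omega^{+}$ and $\omega^{-}$ are harmonic. A square integrable harmonic form on a complete manifold is closed. Taking the coefficient of $d\ell'_{I}$ in $d\omega^{\pm}=0$, we get $d\alpha_{I}^{\pm}=0$.

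Let $\alpha$ be the Fourier coefficient of $\alpha_{I}^{\pm}$ at a positive definite $T$, and let $\mu$ be the covector $d\langle T,Z\rangle$. We have just shown that $\mu\wedge\alpha=0$. Let $\iota_{\mu}$ be the contraction with $\mu$ defined by the quadratic form. Since $\alpha$ is an eigenvector of $\star$, we also have $\iota_{\mu}\alpha=\pm\star(\mu\wedge\star\alpha)=0$. Therefore
$$(\mu,\mu)\,\alpha=\iota_{\mu}(\mu\wedge\alpha)+\mu\wedge\iota_{\mu}\alpha=0.$$
But $(\mu,\mu)$ is a non zero multiple of the Pfaffian of $T$, which does not vanish because $T$ is invertible. We conclude that $\alpha=0$, and then that $\omega=0$.
\end{proof}

\begin{cor}\label{theta type}
The forms $\omega(\Phi,\varphi)$ are of type $\Pi_{1}$.
\end{cor}

\begin{proof}
Let $H$ be the motive of Lemma \ref{submotive}. The space $H^{w,0}=\Omega_{3}(Y)$ is finite dimensional. By Theorem \ref{vanishing} there are $g_{1},\dots,g_{n}\in G(\Q)$ such that the sum of the maps $r_{g_{i}}$ is injective on it. These maps are induced by algebraic correspondences, so they come from a morphism
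$$r:H\rightarrow\bigoplus_{i=1}^{n}h^{w}(\overline{B_{g_{i}}}).$$
By Lemma \ref{splitting} we have $\omega(\Phi,\varphi)=r'(r(\omega(\Phi,\varphi)))$ for some morphism $r'$. Each component of $r(\omega(\Phi,\varphi))$ is of type $\Pi_{1}$ by Proposition \ref{to boundary} and Lemma \ref{formal}. The corollary follows.
\end{proof}

\subsection{The isomorphism}

\begin{thm}\label{main}
The motives $M(\Pi_{1})$ and $M(\pi_{f})$, with coefficients in $E$, are isomorphic over $\Qb$.
\end{thm}

\begin{proof}
Let $F$ be a non zero Yoshida lift. By Proposition \ref{to siegel}, Corollary \ref{theta type} and Lemma \ref{formal}, the form $\omega_{F}$ is of type $\Pi_{1}$. Its class in $H^{3}_{!}(Sh_{2},V_{2})_{\C}$ is non zero and $\pi_{f}$-isotypic. By semisimplicity, some morphism $h^{w}(\overline{\cA_{2}^{a}})_{\C}\rightarrow M(\pi_{f})_{\C}$ does not kill $\omega_{F}$. By composition we obtain
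$$\phi:M(\Pi_{1})_{\C}\rightarrow M(\pi_{f})_{\C}$$
which is non zero on the $(w,0)$-line.

Both motives are defined over $\Q$. Let $\phi'$ be the transform of $\phi$ by the complex conjugation in $\Gal(\Qb/\Q)$, acting trivially on the coefficients. Its Betti realization is $F_{\infty}\circ\phi\circ F_{\infty}$, where the real Frobenius $F_{\infty}$ exchanges the two Hodge lines. Hence $\phi'$ is non zero on the $(0,w)$-line.

By Theorem \ref{endoscopy}, both Betti realizations are the sum of a line of type $(w,0)$ and a line of type $(0,w)$, and morphisms respect these lines. So a general linear combination of $\phi$ and $\phi'$ has non zero determinant. The determinant is then a non zero polynomial function on $\Hom(M(\Pi_{1}),M(\pi_{f}))\otimes_{E}\C$. It does not vanish at some $E$-rational point, and this point is an isomorphism.
\end{proof}

\subsection{Tate classes and periods}

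Let $\lambda$ be a finite place of $E$. We write $M_{\lambda}$ for the $\lambda$-adic realization of $M$. The representations $M(\Pi_{1})_{\lambda}$ and $M(\pi_{f})_{\lambda}$ of $\Gal(\Qb/\Q)$ are isomorphic by \cite{We09}. Here we normalize the Hecke actions on the two sides compatibly. Another convention would twist one of the motives by a Dirichlet character.

\begin{cor}\label{tate}
Every map $M(\Pi_{1})_{\lambda}\rightarrow M(\pi_{f})_{\lambda}$ which is $E_{\lambda}$-linear and commutes with an open subgroup of $\Gal(\Qb/\Q)$ is an $E_{\lambda}$-linear combination of morphisms of motives. Moreover, $M(\Pi_{1})$ and $M(\pi_{f})$ are isomorphic over $\Q$. In particular, Conjecture \ref{conjecture} is true.
\end{cor}

\begin{proof}
By Theorem \ref{main}, it is enough to prove the first assertion for the endomorphisms of $M(\Pi_{1})_{\lambda}$. By a theorem of Ribet (cf. \cite{Ri}), the commutant of a small open subgroup consists of the scalars if $\Pi_{1}$ has no complex multiplication. Otherwise it has dimension two. It is then spanned by the identity and by the operator of twisting by the quadratic character, which is an algebraic correspondence.

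We now take the invariants of $\Gal(\Qb/\Q)$. The morphisms defined over $\Q$ span the space of all Galois equivariant maps, and this space contains an isomorphism. The argument with the determinant gives an isomorphism of motives over $\Q$.
\end{proof}

\begin{cor}\label{periods}
Let $f$ be the newform of $\Pi_{1}$ and let $F$ be a non zero Yoshida lift with algebraic Fourier coefficients. The numbers
$$\int_{c}\omega_{F},\quad c\in H_{w}(\overline{\cA_{2}^{a}},\Q),\qquad\text{and}\qquad\int_{c}\omega_{f},\quad c\in H_{w}(\overline{\cA_{1}^{m}},\Q),$$
span the same $\Qb$-subspace of $\C$.
\end{cor}

\begin{proof}
By the $q$-expansion principle, the forms $(2\pi i)^{w}\omega_{F}$ and $(2\pi i)^{w}\omega_{f}$ are defined over $\Qb$. We extend the coefficients to $\Qb$. The two forms are then the images, under embeddings of $M(\pi_{f})$ and $M(\Pi_{1})$, of de Rham rational generators of the $(w,0)$-lines. Their periods span the same spaces as the coordinates of these generators in Betti bases. The isomorphism of Theorem \ref{main} respects the Betti structures, and it matches the two generators up to an element of $\Qb^{\times}$.
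\end{proof}

\end{document}
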